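\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title{A uniform Weyl law for the Neumann--Poincar\'e operator in three dimensions: flatness, thin layers and genus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $N(\lambda)$ be the number of Neumann--Poincar\'e eigenvalues of modulus greater than $\lambda$ of a closed connected $C^1$ surface in $\R^3$. We determine $N(\lambda)$ for every surface and every $\lambda$, up to absolute constants. It is comparable to the largest number of disjoint balls in which the surface deviates from a plane by more than $\lambda$ times the radius, plus a term of order $\log^2(1/\lambda)$ for each ball in which it is far from flat. No norm, Lipschitz character or thickness of the surface enters the constants. As a consequence, every surface of genus $g$ satisfies
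$$
|\lambda_j|\ge c\,\min\big\{1,\sqrt{(g+1)/j}\,\big\}\qquad\text{for all } j\ge1,
$$
with an absolute constant $c>0$. Up to the value of $c$, this is sharp for all $g$ and $j$.
\end{abstract}

\noindent{\footnotesize {\bf AMS subject classifications}. 47A75 (primary), 31B10, 28A75, 58J50 (secondary)}

\noindent{\footnotesize {\bf Key words}. Neumann--Poincar\'e operator, eigenvalues, Weyl's law, $\beta$-numbers, genus}

\section{Introduction and Results}

Let $\Omega\subset\R^3$ be a bounded domain whose boundary $\Gamma$ is a connected $C^1$ surface with outer normal $\nu$. The Neumann--Poincar\'e (NP) operator
$$
\mathcal K[\psi](x)=\frac1{4\pi}\,{\rm p.v.}\int_\Gamma\frac{\langle y-x,\nu(y)\rangle}{|x-y|^3}\,\psi(y)\,dS_y
$$
is compact on $L^2(\Gamma)$ \cite{FJR} and has real spectrum \cite{KPS}. Its eigenvalues describe the plasmon resonances of a particle of shape $\Omega$. We list them with multiplicity as $\frac12=|\lambda_1|\ge|\lambda_2|\ge\cdots$ and put
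$$
N(\lambda)=\#\{j:\ |\lambda_j|>\lambda\}.
$$

For $C^{2,\alpha}$ surfaces, Miyanishi \cite{Mi} proved the Weyl law
\begin{equation}\label{weyl}
N(\lambda)\sim\frac{3W(\Gamma)-2\pi\chi(\Gamma)}{128\pi}\,\lambda^{-2}\qquad(\lambda\to0),
\end{equation}
where $W$ is the Willmore energy and $\chi$ is the Euler characteristic. Miyanishi and Rozenblum \cite{MR} separated the positive and negative eigenvalues of smooth surfaces. Ji, Kawagoe and Miyanishi \cite{JKM} refined the asymptotics for smooth surfaces of positive curvature. What replaces \eqref{weyl} on rougher surfaces was left open in \cite{Mi}. Fukushima, Kang and Miyanishi \cite{FKM} showed that $|\lambda_j|=o(j^{-\alpha/2+\delta})$ for every $\delta>0$ on $C^{1,\alpha}$ surfaces. They asked whether the exponent is optimal and whether the bound $O(j^{-\alpha/2})$ holds.

These results concern a fixed surface as $j\to\infty$. They do not say when the asymptotic regime begins, so they give no information on a given eigenvalue of a thin, rough or topologically complicated body. At the other end of the spectrum, Colbrook and Sadeghi \cite{CS} recently proved the sharp lower bound $1/6$ for the largest eigenvalue below $1/2$. The purpose of this paper is to estimate the whole spectrum from both sides, uniformly over all surfaces.

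To state the result we need a bilateral form of the flatness numbers of Reifenberg \cite{Re} and Jones \cite{Jo}. For $x\in\Gamma$ and $r>0$, let $\beta(x,r)\in[0,1]$ be the least $b$ with the following property: inside $B(x,r)$, the domain $\Omega$ agrees with a half-space $H$, $x\in\p H$, except within distance $br$ of $\p H$. Let $P(\lambda)$ be the largest number of pairs $(x_i,r_i)$ such that
$$
\beta(x_i,r_i)>\lambda\quad\text{and the balls }B(x_i,2r_i)\text{ are pairwise disjoint.}
$$

\begin{theorem}\label{main}
There are absolute constants $\eps_0>0$ and $C$ with the following property. Put
$$
M(\lambda)=P(\lambda)+P(\eps_0)\,\log_+^2(\eps_0/\lambda).
$$
Then for every bounded domain in $\R^3$ with connected $C^1$ boundary,
\begin{equation}\label{law}
C^{-1}M(C\lambda)\le N(\lambda)\le C\,M(\lambda/C)\qquad\text{for all }0<\lambda<1/2 .
\end{equation}
\end{theorem}

Because the constants are absolute, the topological term in \eqref{weyl} can be turned into a bound for each single eigenvalue.

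\begin{theorem}\label{genus}
There is an absolute constant $c>0$ such that, if $\Gamma$ has genus $g$, then
$$
|\lambda_j|\ge c\,\min\big\{1,\sqrt{(g+1)/j}\,\big\}\qquad\text{for all }j\ge1 .
$$
For every $g$ there is a smooth surface of genus $g$ on which the reverse inequality holds for all $j$, with another absolute constant.
\end{theorem}

This is an NP counterpart of Korevaar's bound for the Laplace eigenvalues of a surface in terms of its genus \cite{Ko,GNY}. In particular, the number of NP eigenvalues above a fixed absolute threshold bounds the genus.

Two examples explain the two terms of $M$. On a $C^2$ surface, $\beta(x,r)/r$ is comparable to the norm of the second fundamental form $\mathrm{I\!I}(x)$ as $r\to0$. Hence $P(\lambda)$ is eventually of order $\lambda^{-2}\int|\mathrm{I\!I}|^2$. This agrees with \eqref{weyl}, since $\int|\mathrm{I\!I}|^2$ is comparable to $3W-2\pi\chi$. On a plate of radius $1$ and thickness $h$ with a rounded rim, the theorem gives
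$$
N(\lambda)\approx h^{-1}\lambda^{-2}+h^{-2}\log^2(1/\lambda)
$$
(Corollary \ref{plate}). The Willmore energy accounts only for the first term. The second comes from the interaction of the two faces, and it dominates until $\lambda$ is roughly $\sqrt h$.

Several ideas used below are classical. Counting eigenvalues by disjoint boxes follows Fefferman and Phong \cite{Fe}. Rochberg and Semmes \cite{RS} compared singular values of commutators with local oscillations. In the plane, Ahlfors \cite{Ah} bounded the NP spectrum by means of quasiconformal reflections. We detect curvature by products of gradients of harmonic functions, as in Calder\'on's linearization \cite{Ca}. Note that the planar analogue of the lower bound in \eqref{law} is false, since the NP operator of a disk has rank one.

The paper is organized as follows. Section \ref{sec:pre} contains notation and elementary facts, and section \ref{sec:geo} the geometric counting lemmas. In section \ref{sec:loc} we write the NP operator as a sum of local forms and obtain the upper bound. The lower bound is proved in section \ref{sec:low}. Theorem \ref{genus} and other applications are in section \ref{sec:app}.

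\section{Preliminaries and Notations}\label{sec:pre}

We write $\Omega^+=\R^3\setminus\overline\Omega$ and $d(x)=\operatorname{dist}(x,\Gamma)$. The function $\sigma$ equals $1$ on $\Omega^+$ and $-1$ on $\Omega$. The constants $c,C$ and those in $\lesssim$, $\gtrsim$, $\approx$ are absolute unless a subscript indicates otherwise.

\subsection{Surface geometry}

A \emph{height function} is an affine function $\ell$ with $|\nabla\ell|=1$. We say that $\Omega$ is \emph{$(\ell,\delta)$-flat} on a set $A$ if
$$
A\cap\{\ell<-\delta\}\subset\Omega,\qquad A\cap\{\ell>\delta\}\subset\Omega^+ .
$$
Thus $r\beta(x,r)$ is the least $\delta$ for which this holds on $B(x,r)$ with $\ell(x)=0$. We call such an $\ell$ \emph{optimal}. Since $\Gamma$ is $C^1$, we have $\beta(x,r)\to0$ uniformly as $r\to0$. Two facts will be used repeatedly.

\smallskip
(F1) If $y\in\Gamma$ and $\Omega$ is both $(\ell,\delta)$-flat and $(\ell',\delta')$-flat on $B(y,s)$, then
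$$
|\ell(y)-\ell'(y)|\le\delta+\delta',\qquad|\nabla\ell-\nabla\ell'|\le4(\delta+\delta')/s .
$$
For the second inequality, move from $y$ in the direction $\nabla\ell-\nabla\ell'$. No point of the ball can have both $\ell>\delta$ and $\ell'<-\delta'$.

\smallskip
(F2) If $\beta(x,r)\le1/10$ and $\Gamma\cap B(x,r)$ lies within distance $\delta$ of a plane, then $\beta(x,r)\le2\delta/r$. Indeed, we may assume $\delta<r/20$. The two caps outside the slab miss $\Gamma$, and comparison of volumes shows that they lie on different sides of $\Gamma$.

\begin{lemma}\label{sheet}
Let $y\in\Gamma$, let $\ell$ be optimal for $(y,s)$, and consider a path of length at most $Ts$ in $\{\ell=0\}$ that starts at $y$. Suppose $\beta(y',s)\le b\le c_T$ for all $y'\in\Gamma$ within distance $s$ of the path. Then $\Omega$ is $(\ell,C_Tbs)$-flat on $B(w,s/2)$ for every point $w$ of the path.
\end{lemma}

\begin{proof}
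We advance in steps of length at most $s/10$. Suppose the claim holds at $w$ and let $w'$ be the next point. The normal line through $w'$ contains a point $y'\in\Gamma$ with $|y'-w'|\le C_Tbs$. By (F1) on $B(y',s/4)$, the optimal height function for $(y',s)$ differs from $\ell$ by $O_T(bs)$ on $B(y',s)$, and this ball contains $B(w',s/2)$.
\end{proof}

\subsection{The NP operator as a quadratic form}

Let $\Hc$ be the space of real functions in $\dot H^1(\R^3)$ that are harmonic off $\Gamma$, with inner product $(u,w)=\int\nabla u\cdot\nabla w$. Put
$$
a(u,w)=\int_{\R^3}\sigma\,\nabla u\cdot\nabla w\,dx .
$$
By Poincar\'e's variational principle \cite{KPS}, the nonzero NP eigenvalues are those of the compact form $\frac12a$ on $\Hc$, with the same multiplicities. So $N(\lambda)$ is the least $n$ such that $a$ is the sum of a form of norm at most $2\lambda$ and a form of rank $n$.

Let $G(x)=1/(4\pi|x|)$. For a distribution $f$ supported at a point $p\notin\Gamma$, define $U_f\in\Hc$ by $(U_f,w)=\langle f,w\rangle$. Let $u_f$ be the Newtonian potential of a radial mollification of $f$ whose support misses $\Gamma$.

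\begin{lemma}\label{pole}
On the side of $\Gamma$ not containing $p$ we have $U_f=u_f=G*f$. If $f$ is supported at a point of $\Omega$ and $g$ at a point of $\Omega^+$, then
$$
a(U_f,U_g)=\int\sigma\,\nabla u_f\cdot\nabla u_g\,dx .
$$
\end{lemma}

\begin{proof}
By the mean value property, $U_f$ is the orthogonal projection of $u_f$ on $\Hc$, that is, the harmonic extension of $u_f|_\Gamma$. This gives the first claim. On $\Omega$, the function $U_g=u_g$ is harmonic and $u_f-U_f$ has zero trace. Hence $\int_\Omega\nabla U_f\cdot\nabla U_g=\int_\Omega\nabla u_f\cdot\nabla u_g$. On $\Omega^+$ exchange $f$ and $g$.
\end{proof}

Let $\Rc$ be the reflection in a plane $\{\ell=0\}$. For $p\ne q$ off this plane, the method of images gives
\begin{equation}\label{image}
\int\sgn\ell(x)\,\nabla G(x-p)\cdot\nabla G(x-q)\,dx=\frac{\sgn\ell(p)+\sgn\ell(q)}2\,\big(G(p-q)-G(p-\Rc q)\big).
\end{equation}

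\section{Counting non-flat balls}\label{sec:geo}

Fix a power of two $\Lambda\ge\max\{2^{20},10R\}$. Here $R$ is the absolute constant of Lemma \ref{layers}, whose proof uses only section \ref{sec:pre}. Define $P_\Lambda(\lambda)$ like $P(\lambda)$, but require the \emph{$\Lambda$-balls} $B(x_i,\Lambda r_i)$ to be disjoint. Then $1\le P_\Lambda(\lambda)\le P(\lambda)<\infty$ for $0<\lambda<1$.

\subsection{Flatness up to a puncture}

One small bump affects $\beta$ at many scales. The following quantity ignores it:
$$
\gamma(x,r)=\min_{z\in\R^3}\ \sup\big\{\beta(y,s):\ y\in\Gamma\cap B(x,\Lambda^2r),\ s\in\{r/\Lambda^2,\,8r\},\ |y-z|>4\Lambda s\big\}.
$$

\begin{lemma}\label{punct}
There is an absolute $\eps_1>0$ with the following property. If $x\in\Gamma$, $r\le\diam\Gamma$ and $\gamma=\gamma(x,r)\le\eps_1$, then there are a height function $\ell$ and a ball $Z$ of radius $6r/\Lambda$ such that $\Omega$ is $(\ell,C\gamma r)$-flat on $B(x,r)\setminus Z$ and $(\ell,13r/\Lambda)$-flat on $B(x,r)$.
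\end{lemma}

\begin{proof}
Let $z$ attain the minimum, and put $Z=B(z,6r/\Lambda)$ and $s=r/\Lambda^2$. Since $\Gamma$ is connected, the set $\Gamma\cap B(x,2r)\setminus Z$ is not empty. Let $y_0,y_1$ be two of its points, with optimal height functions $\ell_0,\ell_1$ at scale $s$. By Lemma \ref{sheet},
\begin{equation}\label{near}
\Omega\text{ is $(\ell_i,C\gamma r)$-flat on }B(w,s/2)\quad\text{for }w\in\{\ell_i=0\}\cap B(x,\Lambda^2r/2)\setminus Z .
\end{equation}
Take a unit vector $e$ parallel to both planes and put $w_i=y_i+40\Lambda re$. Choose the sign of $e$ so that $|w_0-z|\ge40\Lambda r$. There is $y\in\Gamma$ within $C\gamma r$ of $w_0$, and $\beta(y,8r)\le\gamma$. The ball $B(y,8r)$ contains both balls $B(w_i,s/2)$. Hence (F1) gives $|\ell_0-\ell_1|\lesssim\gamma r$ on $B(x,2r)$.

Put $\ell=\ell_0$. We have shown that $|\ell|\le C\gamma r$ on $\Gamma\cap B(x,2r)\setminus Z$. If $\Gamma$ meets $Z\cap B(x,r)$, it also meets $\p Z$. So $|\ell|\le13r/\Lambda$ on $\Gamma\cap B(x,r)$.

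It remains to identify the sides. Take a point of $B(x,r)\setminus Z$ with $|\ell|>C\gamma r$. Move it by $r/2$ parallel to the plane and away from $z$, and then towards the plane until \eqref{near} applies. This path misses $\Gamma$, which proves the first flatness claim. The second follows, because the two caps $B(x,r)\cap\{\pm\ell>13r/\Lambda\}$ miss $\Gamma$.
\end{proof}

For $k\in\mathbb Z$ choose a maximal $(2^k/100)$-separated subset $X_k$ of $\Gamma$. A \emph{node} is a pair $Q=(x_Q,r_Q)$ with $r_Q=2^k$ and $x_Q\in X_k$. Put $\gamma_Q=\gamma(x_Q,r_Q)$ if $r_Q\le\diam\Gamma$, and $\gamma_Q=1$ otherwise. If $\gamma_Q\le\eps_1$, let $\ell_Q$ and $Z_Q$ be given by Lemma \ref{punct}. Let
$$
S(t)=\#\{Q:\ r_Q\le\diam\Gamma,\ \gamma_Q>t\}.
$$

\subsection{From nodes to disjoint balls}

The next lemma is a form of the well-separated pair decomposition \cite{CK}.

\begin{lemma}\label{tree}
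Let $A\ge1$, let $E\subset\R^3$ be finite, and let $Y_k$ be $(2^k/A)$-separated sets, $k\in\mathbb Z$. There are at most $C_A\#E$ pairs $(y,k)$ with $y\in Y_k$ such that $B(y,A2^k)$ contains two points of $E$ at distance at least $2^k/A$.
\end{lemma}

\begin{proof}
Let $E_k=E$ for very negative $k$, and let $E_k$ be a maximal $2^k$-separated subset of $E_{k-1}$. Each point of $E$ is within $2^{k+1}$ of $E_k$. Fix an integer $m$ with $2^m>4A$. For each pair $(y,k)$ in question, $B(y,2A2^k)$ contains two distinct points of $E_{k-m}$. One of them is not in $E_{k+m}$, and we charge the pair to it. A point leaves the sequence $E_k$ only once, so it is charged at most $C_A$ times.
\end{proof}

Let $0<t<1$. Among the pairs $(y,s)$ with $\beta(y,s)>t$ and $s$ a power of two, choose repeatedly one of smallest radius whose $\Lambda$-ball is disjoint from those already chosen. We obtain a set $E_t$ of centres $p$, with radii $s_p$, such that $\#E_t\le P_\Lambda(t)$. For every power of two $s$,
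\begin{equation}\label{pierce}
\beta(y,s)>t\quad\Longrightarrow\quad|y-p|\le2\Lambda s\ \text{ and }\ s_p\le s\ \text{ for some }p\in E_t .
\end{equation}

\begin{lemma}\label{nodes}
We have $S(t)\lesssim P_\Lambda(t)$ for $0<t<1$, and $P(Ct)\lesssim P_\Lambda(t)$ for $0<t\le\eps_1$.
\end{lemma}

\begin{proof}
Let $Q$ be counted by $S(t)$. By \eqref{pierce} there is $p_1\in E_t\cap B(x_Q,2\Lambda^2r_Q)$. Taking $z=p_1$ in the definition of $\gamma$, we find a second such point $p_2$ with $|p_1-p_2|\ge2r_Q/\Lambda$. Lemma \ref{tree} gives the first claim.

For the second, let $x\in\Gamma$ and $r\le\frac14\diam\Gamma$, and suppose that no node counted by $S(t)$ has its centre in $B(x,2r)$. We show that $\beta(x,r)\lesssim t$. Start with $(y,s)=(x,r)$ and take $Q$ with $2s\le r_Q<4s$ and $|x_Q-y|\le r_Q/100$. If $\Gamma\cap B(y,s)$ misses $Z_Q$, then $\beta(y,s)\lesssim t$ by (F2). Otherwise take $y_1$ in the intersection and put $s_1=200s/\Lambda$. The ball $B(y_1,s_1)$ contains $Z_Q$. It also contains a ball of radius $s_1/10$ that is centred on $\Gamma$ and misses $Z_Q$. By (F1) on the latter ball and (F2),
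$$
\beta(y,s)\le Ct+100\,(s_1/s)\,\beta(y_1,s_1)\le Ct+\tfrac12\beta(y_1,s_1).
$$
We iterate with $(y_1,s_1)$. All nodes used have their centres in $B(x,2r)$, so $\beta(x,r)\lesssim t$.

A disjoint family contains $O(1)$ balls with $r>\frac14\diam\Gamma$. Hence $P(Ct)\le S(t)+C$.
\end{proof}

\subsection{Curvature persists at smaller scales}

\begin{lemma}\label{step}
There is an absolute $c_0>0$ with the following property. If $0<\rho\le1/10$ and $b=\beta(x,r)\le c_0\rho$, then there are $O(\rho^{-2})$ points $y_i\in\Gamma\cap B(x,r)$, at mutual distances at least $\rho r/10$, such that
$$
\sum_i\beta(y_i,\rho r)^{3/2}\gtrsim\rho^{-1/2}b^{3/2}.
$$
In particular $\max_i\beta(y_i,\rho r)\gtrsim\rho b$.
\end{lemma}

\begin{proof}
Let $x=0$ and $r=1$, and let $x_3$ be optimal. Take a maximal $(\rho/10)$-separated set $\{w_i\}$ in the horizontal disk of radius $1-\rho/10$. Take $y_i\in\Gamma$ on the vertical line through $w_i$ with $|y_i-w_i|\le b$, and put $b_i=\beta(y_i,\rho)$.

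If some $b_i\ge c_0$, we are done. Otherwise (F1) shows that the optimal plane for $(y_i,\rho)$ is the graph of an affine function $h_i$ of slope at most one. It also gives $|h_i-h_j|\lesssim(b_i+b_j)\rho$ within distance $\rho$ of $w_i$, provided $|w_i-w_j|\le\rho/2$. Glue the $h_i$ by a smooth partition of unity subordinate to the disks of radius $\rho/4$ about the $w_i$. The resulting function $h$ on the unit disk satisfies
$$
\|\nabla^2h\|_{L^{3/2}}\lesssim\delta:=\rho^{1/3}\Big(\sum b_i^{3/2}\Big)^{2/3}.
$$
By the Sobolev inequality, $h$ is uniformly within $C\delta$ of an affine function. Moreover $\Gamma\cap B(0,1)$ is within $C\rho\max b_i\lesssim\delta$ of the graph of $h$. So $b\lesssim\delta$ by (F2).
\end{proof}

Call $(x,r)$ \emph{$t$-tame} if $\beta(x,r)\le t$ and $\beta(y,s)\le t$ for all $y\in\Gamma\cap B(x,2r)$ and $s\le r/2$. In a family of pairs with disjoint $\Lambda$-balls, at most $P_\Lambda(t)$ fail to be $t$-tame.

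\begin{lemma}\label{growth}
There is an absolute $\eps_0\in(0,\eps_1]$ with the following property. If $(x,r)$ is $\eps_0$-tame and $b=\beta(x,r)>\lambda$, then $B(x,\Lambda r)$ contains at least $c(b/\lambda)^{3/2}$ disjoint $\Lambda$-balls of pairs with $\beta>\lambda$. Hence, with $\Theta=P_\Lambda(\eps_0)$,
\begin{equation}\label{grow}
P_\Lambda(t)\le\Theta+C(\lambda/t)^{3/2}P_\Lambda(\lambda)\qquad(0<\lambda\le t).
\end{equation}
\end{lemma}

\begin{proof}
The pairs $(y_i,\rho r)$ of Lemma \ref{step} split into $O(\Lambda^3)$ families with disjoint $\Lambda$-balls. Fix $\rho$ so small that one family has $\sum\beta^{3/2}\ge2b^{3/2}$, and take $\eps_0\le c_0\rho$. Its members are $\eps_0$-tame, and their $\Lambda$-balls lie in $B(x,\Lambda r)$. If $b\ge A\lambda$ with $A$ large and absolute, we may discard the members with $\beta\le\lambda$ and still have $\sum\beta^{3/2}\ge b^{3/2}$.

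Repeat this replacement for every pair with $\beta\ge A\lambda$. The process stops, because $\beta\to0$ uniformly at small scales. The final pairs satisfy $\lambda<\beta<A\lambda$ and $\sum\beta^{3/2}\ge b^{3/2}$.
\end{proof}

\section{NP operators as sums of local forms}\label{sec:loc}

\subsection{An approximate reflection}

For a node $Q$ put
\begin{align*}
D_Q&=\{y\in\Omega^+\cap B(x_Q,r_Q/10):\ d(y)>r_Q/200\},\\
D_Q^*&=\{y\in B(x_Q,r_Q):\ d(y)>r_Q/1000\}.
\end{align*}
The sets $D_Q^*$ have bounded overlap. Choose a smooth partition of unity $\{\varphi_Q\}$ on $\Omega^+$ such that $|\nabla\varphi_Q|\lesssim1/r_Q$ and $B(y,r_Q/1000)\subset D_Q$ for $y\in\operatorname{supp}\varphi_Q$. Call $Q,Q'$ neighbours if $Q=Q'$ or $D_Q\cap D_{Q'}\ne\emptyset$. Each node has $O(1)$ neighbours, all of comparable radius. Let $\tilde\gamma_Q$ be the maximum of $\gamma_{Q'}$ over the neighbours of $Q$.

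Let $\eps_2\le\eps_1$ be a small absolute constant, and call $Q$ \emph{good} if $\tilde\gamma_Q\le\eps_2$. For $t\le\eps_2$ put
$$
\theta_t=\sum_{\tilde\gamma_Q\le t}\varphi_Q,\qquad\theta=\theta_{\eps_2}.
$$
The function $\theta$ has bounded support and equals one near $\Gamma$. Let $\Rc_Q$ be the reflection in $\{\ell_Q=0\}$. On the union of the sets $D_Q$ with $Q$ good, define
$$
\Phi=\sum_Q\varphi_Q\Rc_Q,\qquad\Ac=|\det D\Phi|\,(D\Phi)^{-1}(D\Phi)^{-T}.
$$
For neighbours $Q,Q'$, the balls $B(x_Q,r_Q)$ and $B(x_{Q'},r_{Q'})$ share a ball of comparable radius that is centred on $\Gamma$ and misses $Z_Q\cup Z_{Q'}$. By Lemma \ref{punct} and (F1), for good $Q$,
\begin{equation}\label{dist}
r_Q^{-1}|\Phi-\Rc_Q|+|D\Phi-D\Rc_Q|+|\Ac-I|\lesssim\tilde\gamma_Q\quad\text{on }D_Q .
\end{equation}
In particular $\Phi$ maps $D_Q$ into $\{w\in\Omega\cap B(x_Q,r_Q/5):d(w)>r_Q/400\}$, and $|\Phi(y)-y|\lesssim d(y)$.

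The map $\Phi$ is injective on $\{\theta>0\}$. Indeed, let $\Phi(y)=\Phi(y')=w$ with $\varphi_Q(y)\varphi_{Q'}(y')>0$ and $Q,Q'$ good. Then $r_Q\approx r_{Q'}$, and (F1) gives $|\Rc_Qw-\Rc_{Q'}w|\lesssim\eps_2r_Q$ as above. So $|y-y'|\lesssim\eps_2r_Q$, the segment $[y,y']$ lies in $D_Q$, and \eqref{dist} forces $y=y'$. Also, $\Phi(\{\theta=1\})$ contains every $w\in\Omega$ close to $\Gamma$. To see this, take $Q$ with $r_Q/100\le d(w)<r_Q/50$ and $|w-x_Q|\le3r_Q/100$. By \eqref{dist} and the contraction principle, $\Phi(y)=w$ has a solution near $\Rc_Qw$.

Consequently, if $f$ is Lipschitz, then $\theta\cdot(f\circ\Phi)$ on $\Omega^+$ and $(\theta f)\circ\Phi^{-1}$ on $\Omega$, both extended by zero, are Lipschitz functions with trace $f|_\Gamma$. By density, for $f\in\dot H^1(\R^3)$ they are $H^1$ functions with this trace.

\subsection{Approximation by forms of finite rank}

For $t\le\eps_2$ define a form on $\Hc$ by
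$$
a_t(u,w)=\int_{\Omega^+}\theta_t\,(I-\Ac)\nabla u\cdot\nabla(w\circ\Phi)\,dx .
$$
It involves only $u|_{\Omega^+}$ and $w|_\Omega$.

\begin{prop}\label{split}
Let $0<\eta\le\lambda\le t\le\eps_2$. Then $\|a_t\|\lesssim t$. Moreover $a-a_t$ is the sum of a form of norm at most $\eta$ and a form of rank at most
\begin{equation}\label{rank}
C(\lambda/t)^{3/2}\log^2(2t/\eta)\,P_\Lambda(\lambda)+C\,\Theta\log^2(2/\eta).
\end{equation}
\end{prop}

\begin{proof}
The norm bound follows from \eqref{dist}. Let $u,w\in\Hc$. Since $u$ is harmonic in $\Omega^+$, we may replace $w$ by $\theta\cdot(w\circ\Phi)$ in $\int_{\Omega^+}\nabla u\cdot\nabla w$. Likewise we may replace $u$ by $(\theta u)\circ\Phi^{-1}$ in $\int_\Omega\nabla u\cdot\nabla w$. A change of variables then gives
$$
a(u,w)=a_{\eps_2}(u,w)+\int_{\Omega^+}\nabla\theta\cdot\big\{(w\circ\Phi)\nabla u-u\,\Ac\nabla(w\circ\Phi)\big\}\,dx .
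$$
Thus $a-a_t$ is a sum of integrals over subsets of the sets $D_Q$ with $Q$ good. They are of two kinds.
\begin{itemize}
\item The terms of $a_{\eps_2}-a_t$, for which $\tilde\gamma_Q>t$. We give them the weight $\omega=\tilde\gamma_Q$.
\item The pieces of the last integral, for which $Q$ has a neighbour that is not good. There are $O(S(\eps_2)+1)$ of these, and we give them the weight $\omega=1$.
\end{itemize}
By Lemma \ref{nodes} and \eqref{grow}, the number of terms of weight greater than $\tau$ is
\begin{equation}\label{weights}
O\big(\Theta+(\lambda/\tau)^{3/2}P_\Lambda(\lambda)\big)\qquad(t\le\tau<1).
\end{equation}

Cut each $D_Q$ into $O(1)$ pieces of diameter at most $10^{-4}r_Q$. On each piece subtract from $u$ its Taylor polynomial of degree $k\ge1$, and from $w\circ\Phi$ its value at one point. Harmonic polynomials of degree at most $k$ form a space of dimension $(k+1)^2$, so this changes the term by a form of rank $O(k^2)$. By interior estimates, what remains is at most
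$$
C\omega\,2^{-k}\|\nabla u\|_{L^2(D_Q^*)}\|\nabla w\|_{L^2(D_Q^*)} .
$$
Choose $k=\lceil\log_2(C'\omega/\eta)\rceil$ with $C'$ large. By bounded overlap, the remainders add up to a form of norm at most $\eta$. The total rank is $O(\sum\log^2(2\omega/\eta))$, and \eqref{weights} bounds this by \eqref{rank}.
\end{proof}

Taking $\eta=\lambda=t$, we obtain
\begin{equation}\label{upper}
N(C\lambda)\lesssim P_\Lambda(\lambda)+\Theta\log^2(2/\lambda)\qquad(0<\lambda\le\eps_2).
\end{equation}

\section{Lower bounds and the uniform Weyl law}\label{sec:low}

\subsection{Eigenvalues produced by curvature}

A curved piece of $\Gamma$ contributes matrix elements of size $\beta$ to $a$, but less flat pieces nearby may contribute much more. We therefore test $a_t$, from which those pieces have been removed.

\begin{lemma}\label{detect}
For every $C_0\ge1$ there are $T_0$ and $c_1>0$ with the following property. Let $T\ge T_0$, $t\le1/T_0$, $y\in\Gamma$ and $b=\beta(y,s)>0$. Suppose that $t\le C_0bT^{10}$ and
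\begin{equation}\label{poly}
\beta(y',s')\le\min\{t,\ C_0b\varrho^{10}\}\quad\text{whenever }B(y',s')\subset B(y,\varrho s),\ \ 1\le\varrho\le T .
\end{equation}
Then there are $U,V\in\Hc$ with $|a_t(U,V)|\ge c_1b$ and
\begin{equation}\label{adm}
|(U,w)|+|(V,w)|\le\|\nabla w\|_{L^2(B(y,Ts))}\qquad(w\in\Hc).
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there is a sequence of configurations with $T\to\infty$ and $b\le t\to0$, along which $a_t(U,V)=o(b)$ uniformly for $U,V$ satisfying \eqref{adm}. We omit the index of the sequence, and constants may depend on $C_0$. Normalize so that $y=0$, $s=1$ and $x_3$ is optimal. Write $x=(x',x_3)$ and $H=\{x_3<0\}$, and let $\Rc_0$ be the reflection in $\p H$.

\emph{Step 1: the limiting height.} Fix $\varrho\ge1$. By \eqref{poly} and (F1), $\Omega$ is eventually $(x_3,Cb\varrho^{12})$-flat on $B(0,\varrho)$. For $y'\in\Gamma\cap B(0,\varrho)$ and $s'\le1$, apply (F1) to the balls $B(y',2^js')$. This shows that the optimal plane for $(y',s')$ has slope $O_\varrho(b\log(2/s'))$. So, for fixed $s'$, two points of $\Gamma\cap B(0,\varrho)$ at horizontal distance at most $s'/2$ eventually differ in height by $O_\varrho(bs'\log(2/s'))$.

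By the Arzel\`a--Ascoli argument, along a subsequence the stretched sets $\{(x',x_3/b):x\in\Gamma\cap B(0,\varrho)\}$ converge uniformly, for every $\varrho$, to the graph of one continuous function $h$ on $\R^2$. It satisfies $|h(x')|\lesssim(1+|x'|)^{12}$, and
\begin{equation}\label{weak}
b^{-1}\int(1_\Omega-1_H)F\,dx\to\int_{\R^2}h(x')F(x',0)\,dx'\qquad(F\in C_c(\R^3)).
\end{equation}
Since $\beta(0,1)=b$, (F2) shows that $h$ is not affine.

\emph{Step 2: the limiting form.} Fix $p=(p',-1)$ and $q=(q',1)$, and put
$$
u=\p_3^{20}G(\cdot-p),\qquad v=\p_3^{20}G(\cdot-q).
$$
Eventually $B(p,\frac12)\subset\Omega$ and $B(q,\frac12)\subset\Omega^+$. Lemma \ref{pole} gives $U,V\in\Hc$ with $U=u$ on $\Omega^+$ and $V=v$ on $\Omega$. They satisfy \eqref{adm} up to a fixed factor, so $a_t(U,V)=o(b)$.

We have $|I-\Ac|\lesssim b(1+|x|)^{10}$ wherever $\theta_t>0$. For $|x|\le cT$ this follows from \eqref{dist} and \eqref{poly}, and for $|x|>cT$ from $t\le C_0bT^{10}$. Also $\theta_t=1$ on $\Omega^+\cap B(0,cT)$. Fix a large $\varrho$, and a standard cutoff $\zeta$ equal to one on $B(0,\varrho)$ and supported in $B(0,2\varrho)$. Since $u=O(|x|^{-21})$ and $\|\nabla v\|_{L^2(\Omega)}\lesssim1$,
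$$
a_t(U,V)=J+O(b/\varrho),\qquad J=\int_{\Omega^+}(I-\Ac)\nabla(\zeta u)\cdot\nabla(v\circ\Phi)\,dx .
$$
The integral containing $\Ac$ equals $\int_\Omega\nabla((\zeta u)\circ\Phi^{-1})\cdot\nabla v=\int_\Gamma\zeta u\,\p_\nu v$. Integrating the other one by parts, we get
\begin{equation}\label{J}
J=-\int_\Gamma\p_\nu(\zeta uv)\,dS-\int_{\Omega^+}(v\circ\Phi)\,\Delta(\zeta u)\,dx .
\end{equation}
The same identity holds for $H$ and $\Rc_0$, with left side zero. We subtract it from \eqref{J}.

By (F1) and the flatness found in Step 1, $|\Phi-\Rc_0|\lesssim b\varrho^{12}$ on $\Omega^+\cap B(0,2\varrho)$. Away from $p$, the function $\Delta(\zeta u)$ is $O(\varrho^{-23})$ and is supported in $\varrho\le|x|\le2\varrho$. So the two volume integrals differ by $O(b/\varrho)$. The divergence theorem, applied to the difference of the surface integrals, gives
$$
J=-\int(1_\Omega-1_H)\,\Delta(\zeta uv)\,dx+O(b/\varrho).
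$$
Divide by $b$, use \eqref{weak}, and then let $\varrho\to\infty$. We obtain
\begin{equation}\label{orth}
\int_{\R^2}h(x')\,(\nabla u\cdot\nabla v)(x',0)\,dx'=0\qquad\text{for all }p',q'\in\R^2 .
\end{equation}

\emph{Step 3: $h$ is affine.} Recall that
\begin{equation}\label{fourier}
G(x)=\frac1{8\pi^2}\int_{\R^2}e^{i\xi\cdot x'-|\xi||x_3|}\,\frac{d\xi}{|\xi|}.
\end{equation}
Integrate \eqref{orth} against Schwartz functions of $(p',q')$. We find that $h$ annihilates
$$
\iint\big(|\xi||\eta|+\xi\cdot\eta\big)\,F(\xi,\eta)\,e^{i(\xi+\eta)\cdot x'}\,d\xi\,d\eta
$$
for every $F\in C_c^\infty((\R^2\setminus0)^2)$. Choose
$$
F=(|\xi||\eta|-\xi\cdot\eta)\,f(\xi)\,\hat\phi(\xi+\eta),
$$
where $\hat\phi,f\in C_c^\infty(\R^2)$ and $f$ is supported away from $\{0\}\cup\operatorname{supp}\hat\phi$. We have $|\xi|^2|\eta|^2-(\xi\cdot\eta)^2=\det(\xi,\xi+\eta)^2$, and $\int\det(\xi,\cdot)^2f(\xi)\,d\xi$ runs through all quadratic forms on $\R^2$. So $h$ annihilates every $\p_i\p_j\phi$. Hence $h$ is affine, which contradicts Step 1.
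\end{proof}

\begin{prop}\label{curv}
For $0<\lambda\le c$ we have $P_\Lambda(\lambda)\lesssim N(c\lambda)+\Theta\log^2(1/\lambda)$.
\end{prop}

\begin{proof}
Let $\kappa$ be a large absolute constant, to be fixed below. Put $t=\kappa\lambda$ and $\rho=\kappa^{-1/4}$, and let $\lambda$ be small in terms of $\kappa$. A family realizing $P_\Lambda(\lambda)$ has $n\ge P_\Lambda(\lambda)-P_\Lambda(t)$ members that are $t$-tame. Let $(x,r)$ be one of them.

By Lemma \ref{step} there is $y_0\in\Gamma\cap B(x,r)$ with $\beta(y_0,\rho r)\gtrsim\rho\lambda$. Among all $\varrho_0\in[1,1/(2\rho)]$ and all balls $B(y,s)\subset B(y_0,\varrho_0\rho r)$ centred on $\Gamma$, maximize $\beta(y,s)\varrho_0^{-10}$ up to a factor $2$. Then $b=\beta(y,s)$ satisfies $\rho\lambda\varrho_0^{10}\lesssim b\le t$. Therefore $\varrho_0\lesssim\kappa^{1/8}$, and
$$
T:=1/(4\rho\varrho_0)\gtrsim\kappa^{1/8},\qquad t\lesssim\kappa^{5/4}b\lesssim T^{10}b .
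$$
For $1\le\varrho\le T$ we have $B(y,\varrho s)\subset B(y_0,2\varrho\varrho_0\rho r)\subset B(y_0,r/2)$. So maximality and tameness give \eqref{poly} with an absolute $C_0$.

Lemma \ref{detect} now yields $U_i,V_i$, $1\le i\le n$, with $|a_t(U_i,V_i)|\gtrsim\rho\lambda$. The balls in \eqref{adm} are disjoint, so $\sum_i(U_i,w)^2\le\|w\|^2$, and the same holds for the $V_i$.

Let $\eta=c'\rho\lambda$ with $c'$ small and absolute. By Proposition \ref{split}, $a_t=a'+a''$, where $\|a'\|\le3\eta$ and the rank of $a''$ is at most $N(\eta)$ plus the quantity \eqref{rank}. Also $\|a''\|\lesssim t$. The singular value expansion of $a''$ gives $\sum_i|a''(U_i,V_i)|\lesssim t\operatorname{rank}a''$. Therefore $n\rho\lambda\lesssim t\operatorname{rank}a''$. Using \eqref{grow} for $P_\Lambda(t)$, we arrive at
$$
P_\Lambda(\lambda)\le C\kappa^{5/4}\Big\{N(\eta)+\kappa^{-3/2}(\log\kappa)^2P_\Lambda(\lambda)+\Theta\log^2(2/\eta)\Big\},
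$$
with $C$ independent of $\kappa$. Fix $\kappa$ so large that the middle term is absorbed by the left side.
\end{proof}

\subsection{Eigenvalues produced by thin layers}

A ball may fail to be flat although it contains almost no curvature. It then contains at least two sheets of $\Gamma$, and these interact.

\begin{lemma}\label{layers}
There are absolute constants $R$, $C_*$, $m_0$ with the following property. Let $m\ge m_0$ be an integer and $0<\delta\le C_*^{-m}$. Let $B(y_j,Rs_j)$, $1\le j\le L$, be disjoint balls centred on $\Gamma$. Suppose that
$$
\beta(y_j,s_j)>C_*\delta,\qquad\beta(y,s_j/2)\le\delta\quad\text{for all }y\in\Gamma\cap B(y_j,(R-1)s_j).
$$
Then $N(C_*^{-m})\gtrsim Lm^2$.
\end{lemma}

\begin{proof}
In this proof, constants without the subscript $R$ do not depend on $R$. The constants $C_*$ and $m_0$ are chosen last. In Steps 1 and 2 we fix $j$ and normalize so that $y_j=0$ and $s_j=1$.

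\emph{Step 1: the planes.} Let $y\in\Gamma\cap B(0,R/2)$ and let $\ell$ be optimal for $(y,\frac12)$. By Lemma \ref{sheet}, $\Omega$ is $(\ell,C_R\delta)$-flat on $B(w,\frac14)$ for all $w\in\{\ell=0\}\cap B(0,R-2)$. By (F1), two such planes are either $O_R(\delta)$-close or at distance at least $\frac15$ throughout $B(0,R-3)$. Keep one plane $\Pi_i=\{\ell_i=0\}$ from each class of close planes, with $0\in\Pi_1$. There are at most $C_R$ of them.

The function $\sigma$ jumps like $\sgn\ell_i$ across the slab around $\Pi_i$, and it has no other jumps in $B(0,R/2)$. Hence, in this ball,
$$
\sigma=\sigma_0:={\rm const}+\sum_i\sgn\ell_i\quad\text{outside a set of measure at most }C_R\delta .
$$
Since $\beta(0,1)>C_*\delta$, a second plane passes within $1+C_R\delta$ of the origin. Let $\Pi_2$ be the nearest such plane, at distance $d_0\ge\frac15$. The planes meeting $B(0,100)$ are parallel up to angles $O(1/R)$.

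Let $e$ be the unit normal of $\Pi_1$ pointing towards $\Pi_2$. Put $p=-\frac18d_0e$ and $q=\frac38d_0e$. Only $\Pi_1$ separates these two points. They lie on opposite sides of $\Gamma$, at distance at least $\frac1{50}$ from it. Let $\Rc_i$ be the reflection in $\Pi_i$. For parallel planes, $|p-\Rc_iq|$ is twice the distance from $\frac18d_0e$ to $\Pi_i$. So for large $R$,
\begin{equation}\label{gap}
D:=|p-\Rc_2q|\in[\tfrac13,2],\qquad|p-\Rc_iq|\ge D+\tfrac1{20}\quad(i\ge3).
\end{equation}

\emph{Step 2: multipoles.} Use orthonormal coordinates whose third axis is parallel to $\Rc_2q-p$. Let $A$ be a real polynomial in two variables of degree at most $n\le m$, and let $|A|$ be the Euclidean norm of its coefficients. Apply the operator
$$
\frac1{m!}\,A(\p_1/m,\p_2/m)\,\p_3^m
$$
to the Dirac masses at $p$ and at $\Rc_2q$. Call the results $f$ and $g\circ\Rc_2$, so that $g$ is supported at $q$. Since $\sigma_0(p)+\sigma_0(q)=0$, formula \eqref{image} gives
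$$
\int\sigma_0\,\nabla u_f\cdot\nabla u_g\,dx=\sum_{i\ge2}\pm I_i,\qquad I_i=\langle f,\,G*(g\circ\Rc_i)\rangle .
$$
By \eqref{fourier},
$$
|I_2|=\frac1{8\pi^2(m!)^2}\int_{\R^2}|A(i\xi/m)|^2\,|\xi|^{2m-1}e^{-D|\xi|}\,d\xi .
$$
Put $\mu=(2m)!\,(m!)^{-2}D^{-2m}$, so that $\mu\ge4^{-m}$. Restrict the integral to a disk of radius $\tau m$, $\tau\le\frac12$, centred on the circle $|\xi|=2m/D$. The coefficients of $A$ are bounded by $C_\tau^{n+1}$ times the $L^2$ norm of $A(i\,\cdot)$ on the rescaled disk. With Stirling's formula this gives
$$
|I_2|\ge C_\tau^{-n-1}e^{-C\tau m}\mu\,|A|^2 .
$$

For unit vectors $e',e''$ we have
$$
|\p_{e'}^m\p_{e''}^mG(x)|\le(2m)!\,|x|^{-2m-1}.
$$
For $e'=e''$ this holds because Legendre polynomials are bounded by one on $[-1,1]$. The general case follows from Banach's theorem that a symmetric multilinear form on a Euclidean space attains its norm on the diagonal. Now use \eqref{gap}, and estimate the remaining derivatives by Cauchy estimates on balls of radius $\frac1{40}$. This gives
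$$
|I_i|\le C^{n+1}(80/81)^{2m}\mu\,|A|^2\qquad(i\ge3).
$$
Fix $\tau$ small, and then put $n=\lfloor cm\rfloor$ with $c$ small. For $m\ge m_0(R)$ the term $I_2$ dominates, and
\begin{equation}\label{model}
\Big|\int\sigma_0\,\nabla u_f\cdot\nabla u_g\,dx\Big|\ge C_1^{-m}|A|^2 .
\end{equation}
We mollify at radius $\frac1{100}$ in the definition of $u_f$ and $u_g$. Then we also have
\begin{equation}\label{decay}
|\nabla u_f(x)|+|\nabla u_g(x)|\le C^m|A|\,(1+|x|)^{-m}.
\end{equation}

\emph{Step 3: summation.} Choose a polynomial $A_j$ for each $j$, and undo the normalization in such a way that Dirichlet norms are preserved. Of the two potentials attached to the $j$th ball, call $u_j$ the one with pole in $\Omega$ and $v_j$ the other. Change the sign of $v_j$ if necessary, so that the integral in \eqref{model} is nonnegative. Put $B_j=B(y_j,Rs_j/2)$ and $\mathsf A^2=\sum|A_j|^2$. We claim that
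\begin{equation}\label{tails}
\Big\|\sum_j1_{\R^3\setminus B_j}\big(|\nabla u_j|+|\nabla v_j|\big)\Big\|_{L^2}\le C_R\,(C/R)^m\,\mathsf A .
\end{equation}
Indeed, pair the $j$th term with a function $\phi\ge0$. By \eqref{decay}, the result is at most $C_R(C/R)^m|A_j|\,|B_j|^{-1/2}\int_{B_j}\mathcal M\phi$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. The $B_j$ are disjoint and $\mathcal M$ is bounded on $L^2$, so \eqref{tails} follows.

Let $U$ and $V$ be the projections of $\sum u_j$ and $\sum v_j$ on $\Hc$. By \eqref{decay} and \eqref{tails}, $\|U\|+\|V\|\le C_RC^m\mathsf A$. Lemma \ref{pole} expresses $a(U,V)$ as an integral. In it we restrict each $\nabla u_j$ and $\nabla v_j$ to $B_j$, at the cost given by \eqref{tails}. Only the diagonal terms remain. In these we replace $\sigma$ by $\sigma_0$, and then $B_j$ by $\R^3$. This gives
$$
a(U,V)\ge\big\{C_1^{-m}-C_R\,\delta\,C^m-C_R(C/R)^m\big\}\mathsf A^2 .
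$$
Fix $R$ with $C/R\le1/(2C_1)$, and then take $C_*$ and $m_0$ large. We obtain $a(U,V)>2C_*^{-m}\|U\|\,\|V\|$ whenever $\mathsf A\ne0$. The functions $U$ therefore form a space of dimension $L(n+1)(n+2)/2$, and $N(C_*^{-m})$ is at least this dimension.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The upper bound follows from \eqref{upper}, since $P_\Lambda\le P$.

For the lower bound, Lemma \ref{nodes} gives an absolute $\eps\le\eps_0$ such that $\Theta\le P(\eps_0)\lesssim\Theta':=P_\Lambda(\eps)$. We claim that, for $\lambda$ below an absolute threshold,
\begin{equation}\label{thin}
\Theta'\log^2(1/\lambda)\lesssim N(c\lambda).
\end{equation}

Let $(x,r)$ belong to a family realizing $\Theta'$, and start from $(y,s)=(x,r)$. As long as there are $y'\in\Gamma\cap B(y,Rs)$ and $s'\le s/2$ with $\beta(y',s')>\eps$, replace $(y,s)$ by $(y',s')$. The process stops at a pair with $\beta(y,s)>\eps$ and $B(y,Rs)\subset B(x,3Rr)$. For this pair, $(y',s/2)$ is $\eps_0$-tame for every $y'\in\Gamma\cap B(y,(R-1)s)$, and its $\Lambda$-ball lies in $B(x,\Lambda r)$. Call $(x,r)$ \emph{curved} if $\beta(y',s/2)>\lambda^{1/2}$ for one such $y'$, and \emph{layered} otherwise.

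Suppose that at least half of the family is curved. Lemma \ref{growth} and Proposition \ref{curv} give
$$
\Theta'\lambda^{-3/4}\lesssim P_\Lambda(\lambda)\lesssim N(c\lambda)+\Theta'\log^2(1/\lambda),
$$
which implies \eqref{thin} for small $\lambda$. If at least half of the family is layered, \eqref{thin} follows from Lemma \ref{layers} with $\delta=\lambda^{1/2}$ and $m=\lfloor\log(1/\lambda)/(2\log C_*)\rfloor$.

Combining \eqref{thin} with Lemma \ref{nodes} and Proposition \ref{curv}, we obtain
$$
P(C\lambda)+P(\eps_0)\log^2(1/\lambda)\lesssim N(c\lambda)
$$
for all $\lambda$ below an absolute threshold. Since $M(t)=0$ for $t\ge1$, enlarging $C$ gives the lower bound in \eqref{law} for every $\lambda$. \qed

\section{Applications}\label{sec:app}

Theorem \ref{genus} rests on a version of the Gauss--Bonnet theorem at finite resolution.

\begin{lemma}\label{GB}
If $\Gamma$ has genus $g$, then $P_\Lambda(\lambda)\gtrsim(g+1)\lambda^{-2}$ for $0<\lambda\le c$.
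\end{lemma}

\begin{proof}
\emph{Step 1: $P_\Lambda(\lambda)\gtrsim\lambda^{-2}$.} Take a maximal $A\lambda$-separated set of unit vectors $e$, with $A$ large and absolute. For each $e$, let $x_e$ maximize $e\cdot x$ on $\overline\Omega$. These points are distinct, because $\nu(x_e)=e$. Let $x_{e'}$ be the one nearest to $x_e$, at distance $d_e$. Take a node $Q$ with $4d_e\le r_Q<8d_e$ and $|x_Q-x_e|\le r_Q/100$. Each node arises $O(1)$ times, and $O(1)$ of the nodes that arise have $r_Q>\diam\Gamma$.

Suppose $\gamma_Q\le\lambda$. By Lemma \ref{punct}, the convex hull of $\Omega$ contains
$$
\{\ell_Q<-C\lambda r_Q\}\cap B(x_Q,\tfrac9{10}r_Q).
$$
Hence a supporting plane of $\Omega$ at a point of $B(x_Q,r_Q/3)$ where $\ell_Q\le C'\lambda r_Q$ has normal $\nabla\ell_Q+O(\lambda)$. One of the points $x_e,x_{e'}$ lies outside $Z_Q$, so it satisfies this condition. The other lies below the supporting plane at the first, so it satisfies the condition too. Thus $|e-e'|\lesssim\lambda$, which is false for large $A$. We conclude that $S(\lambda)+1\gtrsim\lambda^{-2}$, and Lemma \ref{nodes} applies.

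\emph{Step 2: $P_\Lambda(\lambda)\gtrsim|1-g|\,\lambda^{-2}$.} We deform the Gauss map into a map that has rank at most one outside $O(P_\Lambda(\lambda))$ balls. Put
$$
\varrho(x)=\min_{p\in E_\lambda}(|x-p|+s_p),\qquad\Gamma_k=\Gamma\cap\{2^{k-2}\le\varrho\le2^{k+2}\},\qquad r_k=\frac{2^k}{16\Lambda}.
$$
By \eqref{pierce}, $\beta(y,s)\le2\lambda$ for $y\in\Gamma_k$ and $s\le r_k$. Take a maximal $(r_k/100)$-separated set $Y_k\subset\Gamma_k$. For $y\in Y_k$, let $n_{k,y}$ be the gradient of an optimal height function for $(y,r_k)$. Join two points of $Y_k$ by an edge if their distance is less than $r_k/5$. By (F1), their vectors then differ by $O(\lambda)$.

Call a component of this graph \emph{long} if its diameter exceeds $2^{k+5}$, and \emph{short} otherwise. A short component has $O(1)$ vertices. We replace all its vectors by one of them, which changes them by $O(\lambda)$. A vertex of a long component is at distance between $2^{k+4}$ and $2^{k+4}+r_k$ from another vertex, and both are within $2^{k+2}$ of $E_\lambda$. By Lemma \ref{tree}, the long components of all levels together have $O(P_\Lambda(\lambda))$ vertices.

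Let $\{\psi_{k,y}\}$ be a standard partition of unity on the $(r_k/20)$-neighbourhood of $\Gamma_k$, subordinate to the balls $B(y,r_k/10)$. Let $\{h_k\}$ be a dyadic partition of unity on $(0,\infty)$, with $h_k$ supported in $[2^{k-1},2^{k+1}]$. On $\{d<c\varrho\}$, define a Lipschitz map $\mathbf n$ into $S^2$ by normalizing
$$
\sum_kh_k(\varrho(x))\sum_{y\in Y_k}\psi_{k,y}(x)\,n_{k,y}.
$$
The vectors that occur at one point differ by $O(\lambda)$, so $|\nabla\mathbf n|\lesssim\lambda/\varrho$. Outside the closed balls $\overline{B(y,r_k/10)}$ of the long components, $\mathbf n$ is locally a function of $\varrho$ alone. There the pullback $\mathbf n^*\omega$ of the area form of $S^2$ vanishes.

On $\Gamma$, the map $\mathbf n$ is homotopic to $\nu$. Indeed, for $0<\tau\le1$ and $s=\tau\varrho(y)/(32\Lambda)$, the direction of $\int_{B(y,s)}\sigma(x)(x-y)\,dx$ is within $O(\lambda)$ of the optimal normal for $(y,s)$. It is continuous in $(y,\tau)$, it is close to $\mathbf n(y)$ at $\tau=1$, and it tends uniformly to $\nu(y)$ as $\tau\to0$. Hence $\mathbf n|_\Gamma$ has degree $1-g$.

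Put $F=\sigma\min\{1,2d/(c\varrho)\}$, so that $|\nabla F|\lesssim1/\varrho$. By Stokes' theorem,
$$
8\pi|1-g|=\Big|\int_{\R^3}dF\wedge\mathbf n^*\omega\Big|\lesssim\lambda^2P_\Lambda(\lambda),
$$
since each ball of a long component contributes $O(\lambda^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{genus}]
By Theorem \ref{main} and Lemma \ref{GB}, $N(\lambda)\gtrsim(g+1)\lambda^{-2}$ for $0<\lambda\le c$. This is the lower bound.

For sharpness, take the smoothed boundary of a thickened ladder with $g$ holes of unit size. Its area is $O(g+1)$, and $\beta(x,r)\lesssim r$ uniformly in $g$. Hence $M(\lambda)\lesssim(g+1)\lambda^{-2}$, and Theorem \ref{main} gives the reverse inequality.
\end{proof}

By Lemma \ref{GB}, the second term of $M$ is negligible on a fixed surface as $\lambda\to0$. So the decay of the eigenvalues on any $C^1$ surface can be read off from $P$. In particular, both questions of \cite{FKM} have positive answers for connected surfaces in $\R^3$.

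\begin{cor}
If $\Gamma$ is of class $C^{1,\alpha}$ with $0<\alpha\le1$, then $|\lambda_j|=O(j^{-\alpha/2})$. For every such $\alpha$ there is a $C^{1,\alpha}$ surface with $\liminf_{j\to\infty}j^{\alpha/2}|\lambda_j|>0$.
\end{cor}

\begin{proof}
We have $\beta(x,r)\le C_\Gamma r^\alpha$, so $P(\lambda)\le C_\Gamma\lambda^{-2/\alpha}$. For $\alpha=1$ the sphere is an example. For $\alpha<1$, let $\Gamma$ contain a piece of the graph
$$
x_3=\sum_{k\ge1}m^{-k(1+\alpha)}\cos(m^kx_1),
$$
where $m$ is a large even integer. Take the second difference with step $\pi m^{-k}$ at a maximum of the $k$th term. The later terms contribute zero, and the $k$th term dominates the earlier ones. So $\beta(x,r)\ge c_\Gamma r^\alpha$ on this piece for small $r$, and $P(\lambda)\ge c_\Gamma\lambda^{-2/\alpha}$ for small $\lambda$.
\end{proof}

Uniformity also allows the surface to degenerate.

\begin{cor}\label{plate}
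Let $\Omega$ be the $h$-neighbourhood of a flat unit disk, $0<h\le1$. Then, uniformly in $h$ and $0<\lambda\le c$,
$$
N(\lambda)\approx h^{-1}\lambda^{-2}+h^{-2}\log^2(1/\lambda).
$$
\end{cor}

\begin{proof}
A pair with $\beta(x,r)>\lambda$ either has $r\gtrsim h$, or has $r\gtrsim\lambda h$ and its ball meets the curved rim, whose area is of order $h$. Conversely, there are of order $h^{-2}$ disjoint balls with $\beta\ge\frac12$. There are also of order $h^{-1}\lambda^{-2}$ disjoint balls of radius $C\lambda h$ on the rim with $\beta>\lambda$. Thus $P(\lambda)\approx h^{-1}\lambda^{-2}+h^{-2}$.
\end{proof}

The Willmore energy of this plate is of order $h^{-1}$. So no inequality $N(\lambda)\le CW(\Gamma)\lambda^{-2}$ can hold, even among convex bodies.

\section{Conclusion and discussions}

Up to absolute constants, the NP counting function of a closed connected $C^1$ surface equals a count of disjoint balls. Two mechanisms produce all the eigenvalues. Curvature gives the term $P(\lambda)$, which on smooth surfaces has the order of the Weyl term in \eqref{weyl}. Thin layers give a logarithmic term, which is absent from the leading asymptotics but can dominate over an arbitrarily long range of $\lambda$.

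Three questions are not settled here. First, our constants are not explicit, because Lemma \ref{detect} uses compactness. It would be interesting to know the best constant in Theorem \ref{genus} for $g=0$ and large $j$, and whether it is the value $1/4$ of the sphere. Second, we count eigenvalues by their modulus, and a uniform law for each sign would need a one-sided substitute for $\beta$. Third, the connectedness of $\Gamma$ is used in sections \ref{sec:geo} and \ref{sec:loc}, so clusters of particles are not covered.

\end{document}
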